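\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Bad}{\mathcal{B}}
\newcommand{\Cl}{\mathcal{C}}
\newcommand{\sca}[2]{\langle #1\vert #2\rangle}
\begin{document}
\title{Gluing methods for the fluctuations of random Lipschitz surfaces}
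\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the order of the fluctuations of a uniformly chosen real-valued Lipschitz function on a finite subset of $\Z^d$, $d\geq2$, with zero boundary values. Its covariance is bounded above and below, as a quadratic form, by constant multiples of the Green function. The heights are therefore of order $1$ when $d\geq3$, and of order $\sqrt{\log n}$ at the center of a square of side $n$. This answers a question raised by Brascamp, Lieb and Lebowitz in 1975.

We also treat other gradient models: (i) for every even convex potential, the variance of a height is comparable to the Green function, with constants depending only on $d$ once the potential is normalized; (ii) for every even potential that is non-decreasing on $[0,\infty)$ and defines a finite measure, the surface is localized when $d\geq3$.

The proofs use a variance inequality in low-dimensional convex slices of the space of configurations. These local inequalities are glued in two ways, by summing over the shapes of the slices or by routing an electric current around the places where they degenerate.
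\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $d\geq2$ and let $\Lambda\subset\Z^d$ be finite and non-empty. We identify $\R^\Lambda$ with the functions on $\Z^d$ that vanish outside $\Lambda$. We denote by $E(\Lambda)$ the set of nearest-neighbor edges with at least one endpoint in $\Lambda$, each given an arbitrary orientation. For $e=(v,w)$ we write $\nabla_e\varphi=\varphi_v-\varphi_w$.

\begin{definition}[Potentials and surfaces]\label{d:pot}
A \emph{monotone potential} is an even function $U:\R\to[0,\infty]$, non-decreasing on $[0,\infty)$, such that $U(t)\to0$ as $t\to0$ and $\sigma_U:=\int_\R e^{-U}<\infty$. The associated \emph{random surface} is the random element $\varphi$ of $\R^\Lambda$ with density proportional to
$$
\exp\Bigl(-\sum_{e\in E(\Lambda)}U(\nabla_e\varphi)\Bigr).
$$
\end{definition}

Up to an additive constant, every even convex function with $0<\int e^{-U}<\infty$ is a monotone potential. The \emph{hammock potential} equals $0$ on $[-1,1]$ and $+\infty$ elsewhere. Its surface is uniformly distributed among the $1$-Lipschitz functions that vanish outside $\Lambda$.

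The question studied here is how large $\varphi$ is when $\Lambda$ is large. For $U(t)=t^2/2$ the surface is the Gaussian free field. Its covariance is the Green function $G_\Lambda$, the inverse on $\R^\Lambda$ of the operator $(-\Delta h)_v=\sum_{w\sim v}(h_v-h_w)$. One always has $G_\Lambda(x,x)\geq1/2d$. This quantity is bounded uniformly in $\Lambda$ when $d\geq3$, and it is of order $\log n$ at the center of a square of side $n$. Other potentials are expected to give the same orders of magnitude. The basic result in this direction is the following.

\begin{theorem}[Brascamp, Lieb and Lebowitz \cite{BLL}]
If $U$ is even and $U''\geq\kappa>0$, then $\Var\sca f\varphi\leq\kappa^{-1}\sca f{G_\Lambda f}$ for all $f\in\R^\Lambda$.
\end{theorem}

The same paper asks what happens for potentials that are not uniformly convex, and in particular for the hammock potential. Upper bounds of the expected order have since been obtained in several cases. Magazinov and Peled \cite{MaP} treat, on tori, convex potentials with $U''>0$ almost everywhere on $\{U<\infty\}$. Dario \cite{Da} allows $U''$ to vanish on a bounded set, provided it grows like a power at infinity. Sellke \cite{Se} proves localization on $\Z^d$, $d\geq3$, and on more general graphs, when $U'(t)\geq\min(\eps t,(1+\eps)/t)$ for $t>0$; convexity is not needed there.

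None of these results covers the hammock potential, whose Hamiltonian is constant wherever it is finite. For this model, Peled \cite{Pe} proved localization when $d$ is sufficiently large. Mi\l o\'s and Peled \cite{MiP} proved the logarithmic lower bound on the variance when $d=2$; see also \cite{CP}. To our knowledge, localization in dimension three and the logarithmic upper bound in dimension two have remained open. (The works on gradient models known to us date from 2025 or earlier.)

\subsection{The case of uniform Lipschitz functions}

Our first result is a Poincar\'e inequality in the gradient variables, with a constant independent of $\Lambda$.

\begin{theorem}\label{t:hammock}
Let $U$ be the hammock potential and let $p>2$. There exists $C_{d,p}$ such that, for every $\Lambda$ and every $\Phi\in C^1(\R^{E(\Lambda)})$,
\begin{equation}\label{e:poincare}
\Var\bigl(\Phi(\nabla\varphi)\bigr)\leq C_{d,p}\sum_{e\in E(\Lambda)}\bigl\|\partial_e\Phi(\nabla\varphi)\bigr\|_{L^p}^2 .
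\end{equation}
In particular, for every $f\in\R^\Lambda$,
\begin{equation}\label{e:domination}
\Var\sca f\varphi\leq C_d\,\sca f{G_\Lambda f}.
\end{equation}
\end{theorem}

Taking for $f$ the indicator of a vertex answers the question of \cite{BLL} in all dimensions. No regularity of $\Lambda$ is required.

\subsection{The case of monotone potentials}

For the height of a single vertex, we can treat the whole class of Definition \ref{d:pot}.

\begin{theorem}\label{t:monotone}
Let $U$ be a monotone potential. For every $\eps>0$ there exists $t=t(d,U,\eps)$ such that, for every $\Lambda$ and every $x\in\Lambda$,
\begin{equation}\label{e:tight}
\P\bigl(|\varphi_x|>t\sqrt{G_\Lambda(x,x)}\bigr)\leq\eps.
\end{equation}
If $U$ is convex, then
\begin{equation}\label{e:convex}
\Var(\varphi_x)\leq C_d\,\sigma_U^2\,G_\Lambda(x,x).
\end{equation}
\end{theorem}

Thus every monotone potential is localized when $d\geq3$. The potential may have flat parts, jumps or hard walls, and $e^{-U}$ may have no finite moment.

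\subsection{Lower bounds}

The next statement shows that \eqref{e:domination} and \eqref{e:convex} are sharp. It extends the bounds of \cite{MiP,CP} to all linear statistics.

\begin{theorem}\label{t:lower}
Let $U$ be a monotone potential. There exists $c=c(d,U)>0$ such that $\E\sca f\varphi^2\geq c\sca f{G_\Lambda f}$ for every $\Lambda$ and every $f\in\R^\Lambda$. If $U$ is convex, one can take $c=c_d\sigma_U^2$.
\end{theorem}

\begin{corollary}
For every convex potential $U$, every $\Lambda$ and every $x\in\Lambda$,
$$
c_d\,\sigma_U^2\,G_\Lambda(x,x)\leq\Var(\varphi_x)\leq C_d\,\sigma_U^2\,G_\Lambda(x,x).
$$
For the hammock potential, $c_dG_\Lambda\leq\operatorname{Cov}(\varphi)\leq C_dG_\Lambda$ as quadratic forms.
\end{corollary}

\subsection{Proof strategies and organization of the paper}

We borrow our scheme from the work of Letrouit and M\'erigot \cite{LM} on the stability of optimal transport. They need a variance inequality on a domain where the Brascamp--Lieb inequality does not apply. They prove it on small convex pieces, and bound each local variance by a share of a non-negative, additive quantity. The pieces overlap boundedly, so the local inequalities can be summed. Chains of pieces, or the Laplacian of a graph, then lead to the global inequality.

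Here the space of configurations is a convex polytope of very large dimension, and the small pieces are the slices obtained by freezing all heights except a few. The additive quantity is $\sum_v\E|DX_v|^2$, where $X$ is the gradient of the solution of a Neumann problem in the polytope. Bounding variances through such a problem is classical; see \cite{HS,NS} for lattice fields and \cite{Kl} for convex bodies. For a uniformly convex potential, the Hessian of the Hamiltonian controls the increments $\nabla_eX$. Our Hessian is zero, and we use the boundary condition instead: $\nabla_eX$ vanishes on the facet where the constraint on $e$ is saturated. If a slice reaches that facet with room to spare, the variance inequality in the slice controls $\nabla_eX$ on the whole slice.

Section \ref{s:local} contains this local inequality. In Section \ref{s:hammock} we sum it over all slices, which proves Theorem \ref{t:hammock}. In Section \ref{s:monotone} we write a monotone potential as a mixture of hammock potentials, keep only slices of a fixed size, and glue along a percolation cluster. Mixtures of this kind are used in \cite{CP,Se}, and percolation combined with effective conductances is used in \cite{MaP,Se}. Theorem \ref{t:lower} is proved in Section \ref{s:lower}, and a Peierls estimate is deferred to Appendix \ref{a:peierls}.

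\subsection{Notation}

Constants $C_d,c_d>0$ depend only on $d$ and may change from line to line. The symbol $\nabla$ denotes increments on the lattice. The Euclidean gradient in $\R^\Lambda$ is written $D$, and $D_S$ is its part in the variables $(\varphi_v)_{v\in S}$. The indicator of a set or an event $A$ is $\chi_A$. Distances and diameters in $\Z^d$ refer to $|\cdot|_\infty$ unless stated otherwise. Two vertices are $*$-adjacent if they are at distance $1$. Without the $*$, paths and connectedness refer to nearest neighbors. At most $N^k$ connected sets of $k$ vertices contain a given vertex, with $N=N(d)$.

\section{Variance inequalities in Lipschitz polytopes}\label{s:local}

In this section we fix positive \emph{widths} $a=(a_e)_{e\in E(\Lambda)}$. We denote by $\P_a$ the uniform probability measure on
$$
K_a=\{\varphi\in\R^\Lambda : |\nabla_e\varphi|\leq a_e\ \text{ for all } e\in E(\Lambda)\}.
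$$
We use three classical facts. First, a linear image of the uniform measure on a symmetric convex body has an even log-concave density, which is therefore maximal at the origin. Second, an even log-concave probability density $p$ on $\R$ satisfies
\begin{equation}\label{e:p0}
\int t^2p(t)\,dt\leq\frac1{2p(0)^2}.
\end{equation}
Third, if $Q$ is a convex body in any dimension and $g\in H^1(Q)$ has mean $g_Q$, then \cite{PW,Be}
\begin{equation}\label{e:PW}
\int_Q|g-g_Q|^2\leq\frac{\diam(Q)^2}{\pi^2}\int_Q|Dg|^2 .
\end{equation}

\subsection{Tight edges are sparse}

The \emph{gap} of $e\in E(\Lambda)$ is $a_e-|\nabla_e\varphi|$. An edge is \emph{$\delta$-tight} if its gap is less than $\delta$. A vertex of $\Lambda$ is $\delta$-tight if it belongs to such an edge. For equal widths, estimates like the next one are proved in \cite{MiP} by reflection positivity and in \cite{CP} by a cluster algorithm. We give a proof based on convexity.

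\begin{lemma}\label{l:sparse}
Let $I\subset\Lambda$ consist of pairwise non-adjacent vertices, and let $b_v$ be the smallest width of an edge containing $v$. Then
$$
\P_a(\text{all } v\in I \text{ are $\delta$-tight})\leq\prod_{v\in I}\frac{4d^2\delta}{b_v}.
$$
\end{lemma}

\begin{proof}
Write $I=\{v_1,\dots,v_n\}$, and orient the edges containing $v_i$ away from $v_i$. For each $i$ choose such an edge $e_i$. A union bound over these edges and the signs of their increments reduces the lemma to showing that the density of $(\nabla_{e_i}\varphi)_{i\leq n}$ is at most $\prod_i d/b_{v_i}$. This density is maximal at $0$. Its value there is the product over $i$ of the density at $0$ of $\nabla_{e_i}\varphi$ under $\P^i$, the uniform measure on
$$
K_a\cap\{\nabla_{e_j}\varphi=0\text{ for all }j<i\}.
$$

The edges $e_j$, $j<i$, do not contain $v_i$. Under $\P^i$, given the other heights, $\varphi_{v_i}$ is therefore uniform on an interval, of length $\ell$ say. The density of $\nabla_{e_i}\varphi$ is at most $\E^i[1/\ell]$. If $\varphi_{v_i}$ is within $t$ of the top of its interval, then $\nabla_e\varphi\geq a_e-t$ for some $e\ni v_i$. Each $\nabla_e\varphi$ has an even unimodal density supported in $[-a_e,a_e]$. Hence, for $t\leq b_{v_i}$,
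$$
\E^i\min(1,t/\ell)\leq\sum_{e\ni v_i}\frac t{2a_e}\leq\frac{dt}{b_{v_i}} .
$$
Dividing by $t$ and letting $t\to0$ gives $\E^i[1/\ell]\leq d/b_{v_i}$.
\end{proof}

\subsection{The local inequality}

The \emph{wired graph} has vertex set $\Lambda\cup\{o\}$. It contains the edges of $\Z^d$ with both endpoints in $\Lambda$. Each $v\in\Lambda$ with a neighbor outside $\Lambda$ is also joined to $o$ by one edge, whose width is the smallest width of an edge from $v$ to $\Lambda^c$. We set $\varphi_o=0$. The wired graph has no multiple edges, and its constraints define the same polytope $K_a$.

The \emph{length} $|\gamma|$ of a path $\gamma=(u_0,\dots,u_n)$ in this graph is the sum of its widths. For $\varphi\in K_a$, its \emph{descending slack} is $|\gamma|-\varphi_{u_0}+\varphi_{u_n}$, and its \emph{ascending slack} is $|\gamma|+\varphi_{u_0}-\varphi_{u_n}$. Both are additive along the path, and both are at least the sum of the gaps of its edges.

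\begin{definition}\label{d:free}
Let $e=(v,w)$ be an edge of the wired graph and let $\kappa>0$.
\begin{itemize}
\item The edge $e$ is \emph{$\kappa$-essential} if every path from $v$ to $w$ that avoids $e$ has length at least $a_e+\kappa$.
\item Let $S\subset\Lambda$ and $\varphi\in K_a$. An \emph{escape} is a path, possibly reduced to one vertex, whose last vertex is its only vertex outside $S$, and which either starts at $v$ and has descending slack less than $2a_e+\kappa$, or starts at $w$ and has ascending slack less than $2a_e+\kappa$.
\item The edge $e$ is \emph{free in $S$} at $\varphi$ if no two escapes end at different vertices.
\end{itemize}
\end{definition}

\begin{proposition}\label{p:local}
Let $e=(v,w)$ be $\kappa$-essential and let $S\subset\Lambda$ have $k$ elements. Assume that $\kappa$ and the widths of all edges meeting $S$ are at most $A$. If $g\in H^1(K_a)$ has zero trace on $K_a\cap\{\nabla_e\varphi=a_e\}$, then
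\begin{equation}\label{e:local}
\E_a\bigl[g^2\chi_{\{e\text{ is free in }S\}}\bigr]\leq2A^2k^3\Bigl(1+\frac{2a_e}\kappa\Bigr)^k\,\E_a|D_Sg|^2 .
\end{equation}
\end{proposition}

\begin{proof}
If $e$ does not meet $S$, it is never free, so we assume that it does. Let $K^+$ be the polytope defined by the constraints of the wired graph, except that the one on $e$ is relaxed to $-a_e\leq\nabla_e\varphi\leq a_e+\kappa$. Extended by zero, $g$ belongs to $H^1(K^+)$. Fix $\varphi\in K_a$ at which $e$ is free, and let $Q\subset\R^S$ be the slice of $K^+$ formed by the configurations equal to $\varphi$ outside $S$.

\smallskip\noindent\emph{Step 1: $Q$ contains a point $z$ with $\nabla_ez=a_e+\kappa$.}
Let $\rho$ be the distance defined by the widths in the wired graph with $e$ removed. Set
$$
\alpha=\min_{u\notin S}\bigl(\varphi_u+\rho(v,u)\bigr)\geq\varphi_v,\qquad
\beta=\max_{u\notin S}\bigl(\varphi_u-\rho(w,u)\bigr)\leq\varphi_w ,
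$$
where infinite values are allowed. We claim that $\alpha-\beta\geq a_e+\kappa$. If $\alpha-\varphi_v$ or $\varphi_w-\beta$ is at least $2a_e+\kappa$, this follows from $\varphi_v-\varphi_w\geq-a_e$. Otherwise, take paths realizing $\alpha$ and $\beta$ and stop them when they first leave $S$. This does not increase their slacks, so they are still optimal, and they are escapes. They end at a common vertex $u$, and
$$
\alpha-\beta=\rho(v,u)+\rho(w,u)\geq\rho(v,w)\geq a_e+\kappa .
$$

Since $\varphi_v-\varphi_w\leq a_e$, we can now choose $z_v\in[\varphi_v,\alpha]$ and $z_w\in[\beta,\varphi_w]$ with $z_v-z_w=a_e+\kappa$. Put $z=\varphi$ outside $S$. This is consistent, because $\alpha=\varphi_v$ if $v\notin S$, and $\beta=\varphi_w$ if $w\notin S$. The function $z$ is $1$-Lipschitz for $\rho$ on the set where it has been defined. Any $1$-Lipschitz extension to $S$ belongs to $Q$.

\smallskip\noindent\emph{Step 2: the variance inequality in $Q$.}
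Let $\theta=\kappa/(2a_e+\kappa)$. On the subset $z+\theta(Q-z)$ of $Q$, the increment along $e$ is at least $a_e$, so $g=0$. This subset has volume $\theta^k|Q|$. Hence $\theta^k|Q|\,g_Q^2\leq\int_Q|g-g_Q|^2$, and
$$
\int_Qg^2\leq2\theta^{-k}\int_Q|g-g_Q|^2 .
$$
Each vertex of $S$ is joined to the complement of $S$ by at most $k$ edges meeting $S$. On $Q$, the increment along each of them ranges over an interval of length at most $3A$. Thus $\diam(Q)^2\leq9A^2k^3$, and \eqref{e:PW} gives
$$
\int_Qg^2\leq2A^2k^3\theta^{-k}\int_Q|D_Sg|^2 .
$$
This holds for almost every slice that contains a configuration at which $e$ is free. Integrating over the heights outside $S$ proves \eqref{e:local}.
\end{proof}

\subsection{Tangent vector fields}

A field $X\in H^1(K_a;\R^\Lambda)$ is \emph{tangent} if its normal trace on $\partial K_a$ vanishes. We set $X_v=0$ for $v\notin\Lambda$. Tangency then means that $\nabla_eX=X_v-X_w$ has zero trace on each facet of $K_a$ of the form $\{\nabla_e\varphi=\pm a_e\}$. In particular, Proposition \ref{p:local} applies to $g=\nabla_eX$ for every essential edge $e$.

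\begin{lemma}\label{l:neumann}
Let $h\in L^2(\P_a)$ have mean zero. There is a tangent field $X$ such that
\begin{equation}\label{e:stein}
\E_a[hF]=\E_a\sca X{DF}\quad\text{for all Lipschitz }F,
\end{equation}
and
\begin{equation}\label{e:bochner}
\sum_{v\in\Lambda}\E_a|DX_v|^2\leq\E_ah^2 .
\end{equation}
Given $x\in\Lambda$ and $\tau\in(0,1]$, there is also a tangent field that satisfies \eqref{e:stein} and, with $D'=D_{\Lambda\setminus\{x\}}$,
\begin{equation}\label{e:bochner2}
\sum_{v\neq x}\E_a|D'X_v|^2+\tau^{-1}\,\E_a|D'X_x|^2\leq\E_ah^2 .
\end{equation}
\end{lemma}

\begin{proof}
In a bounded convex domain, the solution of the Neumann problem $-\Div Du=h$, $\partial_\nu u=0$, belongs to $H^2$. Its Hessian satisfies $\int\sum_{i,j}(\partial_{ij}u)^2\leq\int h^2$; see \cite[Theorem 3.1.1.1 and the proof of Theorem 3.2.1.3]{Gr}. We take $X=Du$.

For the second statement, apply this result in the coordinates $\psi_x=\tau^{-1/2}\varphi_x$ and $\psi_v=\varphi_v$ for $v\neq x$, in which the domain is still convex. If $Y$ is the resulting field, set $X_x=\tau^{1/2}Y_x$ and $X_v=Y_v$ for $v\neq x$.
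\end{proof}

\section{Proof of Theorem \ref{t:hammock}: uniform Lipschitz functions}\label{s:hammock}

In this section all widths are equal to $1$. Since the wired graph has no multiple edges, all its edges are $1$-essential.

\subsection{Choice of the slices}

For $v,w\in\Z^d$, define the finite random sets
$$
T^-(v)=\{u\in\Z^d:\varphi_u+|u-v|_1<\varphi_v+3\},\qquad
T^+(w)=\{u\in\Z^d:\varphi_u-|u-w|_1>\varphi_w-3\}.
$$

\begin{lemma}\label{l:shadow}
The sets $T^\pm(v)$ are connected and contain $v$. For every $M\geq1$, one has $\E M^{|T^\pm(v)|}\leq C_{d,M}$.
\end{lemma}

\begin{proof}
By symmetry it suffices to consider $T=T^-(v)$. The function $\psi_u=\varphi_u-\varphi_v+|u-v|_1$ vanishes at $v$. It does not decrease along a step that increases $|u-v|_1$. Hence $\psi\geq0$, and $T=\{\psi<3\}$ is stable under steps towards $v$. In particular $T$ is connected.

Fix $0<\delta<1/4d^2$ and let $R=\lceil6/\delta\rceil$. Consider the maximal segments in $T$ that start on a hyperplane $\{u_i=v_i\}$, leave it orthogonally in one of the two directions, and have $n\geq R$ edges. They are edge-disjoint. Every $u\in T$ with $|u-v|_\infty\geq R$ lies on one of them, and is not its starting point. Along such a segment, $\psi$ increases by less than $3$ in total. So at least $n-3/\delta\geq n/2$ of its increments are smaller than $\delta$, and the corresponding edges are $\delta$-tight.

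Consequently, if $|T|=k\geq2(2R)^d$, then $T$ contains at least $k/4$ tight edges. It thus contains at least $k/8d$ tight vertices of $\Lambda$, half of which have the same parity. Lemma \ref{l:sparse} gives
$$
\P(|T|=k)\leq(2N)^k(4d^2\delta)^{k/16d}.
$$
For $\delta$ small in terms of $d$ and $M$, this is at most $(2M)^{-k}$.
\end{proof}

\subsection{Gluing variance inequalities}

For $e=(v,w)\in E(\Lambda)$, let $T_e=T^-(v)\cup T^+(w)$. This is a connected set containing $v$. We view $e$ as an edge of the wired graph by reading an endpoint outside $\Lambda$ as $o$.

On the event $\{T_e=T\}$, the edge $e$ is free in $S=T\cap\Lambda$. Indeed, a path inside $\Lambda$ that starts at $v$ and has descending slack less than $3$ ends in $T^-(v)$. The same holds for ascending paths from $w$ and the set $T^+(w)$. So every escape ends at $o$.

Let $X$ be a tangent field. Proposition \ref{p:local} with $A=\kappa=1$ gives, for $|T|=k$,
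$$
\E\bigl[(\nabla_eX)^2\chi_{\{T_e=T\}}\bigr]\leq2k^33^k\,\E|DX_v-DX_w|^2 .
$$
Choose $M=M(d)$ such that $\sum_{k\geq1}2k^3(3N/M)^k\leq1$, and set $W_e=M^{|T_e|}$. We multiply by $M^{-k}$ and sum over the connected sets $T\ni v$. We then sum over $e$, using that each vertex belongs to $2d$ edges. This yields
\begin{equation}\label{e:glued}
\sum_{e\in E(\Lambda)}\E\Bigl[\frac{(\nabla_eX)^2}{W_e}\Bigr]\leq4d\sum_{v\in\Lambda}\E|DX_v|^2 .
\end{equation}

\subsection{Conclusion of the proof}

Let $F=\Phi(\nabla\varphi)$, and let $X$ be the field that satisfies \eqref{e:stein} and \eqref{e:bochner} for $h=F-\E F$. By the chain rule, the Cauchy--Schwarz inequality and \eqref{e:glued},
$$
\Var(F)=\sum_e\E\bigl[\partial_e\Phi\;\nabla_eX\bigr]\leq\Bigl(\sum_e\E\bigl[W_e(\partial_e\Phi)^2\bigr]\Bigr)^{1/2}\bigl(4d\Var(F)\bigr)^{1/2}.
$$
Hence $\Var(F)\leq4d\sum_e\E[W_e(\partial_e\Phi)^2]$. By Lemma \ref{l:shadow}, every moment of $W_e$ is bounded uniformly in $e$ and $\Lambda$. H\"older's inequality now gives \eqref{e:poincare}.

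To obtain \eqref{e:domination}, put $g=G_\Lambda f$. Then $\sca f\varphi=\sum_e\nabla_eg\,\nabla_e\varphi$ and $\sum_e(\nabla_eg)^2=\sca f{G_\Lambda f}$. \qed

\section{Proof of Theorem \ref{t:monotone}: monotone potentials}\label{s:monotone}

\subsection{Random widths}

There is a probability measure $\lambda$ on $(0,\infty)$ such that $e^{-U(t)}=\lambda([|t|,\infty))$ for almost every $t$. It satisfies $2\int t\,d\lambda=\sigma_U$. From now on, $\P$ denotes the law of a pair $(a,\varphi)$, proportional to
$$
\chi_{K_a}(\varphi)\,d\varphi\prod_{e\in E(\Lambda)}d\lambda(a_e).
$$
The marginal law of $\varphi$ is that of the random surface, and its conditional law given $a$ is $\P_a$. For $A\geq1$, set
$$
\omega(A)=\lambda\bigl((0,1/A)\bigr)+\frac2{\sigma_U}\int_{(A,\infty)}t\,d\lambda(t).
$$
This quantity tends to $0$ as $A\to\infty$.

\begin{lemma}\label{l:widths}
Conditionally on the other widths, $a_e\notin[1/A,A]$ has probability at most $\omega(A)$. If $U$ is convex and $\sigma_U=1$, then $\omega(A)\leq C/A$ for a universal constant $C$.
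\end{lemma}

\begin{proof}
The conditional law is proportional to $Z(t)\,d\lambda(t)$, where $Z(t)$ is the volume of $K_a$ when $a_e=t$. We have $Z(t)=\int_{-t}^tr$, where $r$ gives the volumes of parallel sections of a symmetric convex set and is therefore even and log-concave. So $Z$ is non-decreasing and $Z(t)/t$ is non-increasing. It follows that the conditional law is stochastically larger than $\lambda$, and stochastically smaller than $2t\,d\lambda(t)/\sigma_U$. This proves the first claim.

Let $U$ be convex with $\sigma_U=1$, and let $s=\lambda((0,b))>0$. By convexity, $e^{-U(t)}\leq e^{-st/b}$ for $t>b$. Thus $1/2\leq b+b/s\leq2b/s$, that is, $s\leq4b$. Moreover $e^{-U(1)}\leq1/2$, so $e^{-U(t)}\leq2^{-t}$ for $t\geq1$. Hence $\int t^2d\lambda\leq C$, and the second claim follows.
\end{proof}

Given $B\geq1$ and $\delta>0$, we call $v\in\Lambda$ \emph{defective} if it is $\delta$-tight or belongs to an edge whose width is not in $[1/B,B]$. For any $q\in(0,1)$ we can choose $B$, and then $\delta$, such that $2d\,\omega(B)+4d^2B\delta\leq q^2$. Then
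\begin{equation}\label{e:defects}
\P(\text{all vertices of }T\text{ are defective})\leq q^{|T|}\qquad\text{for every finite }T\subset\Z^d .
\end{equation}
To see this, we may assume $T\subset\Lambda$. Choose $I\subset T$ of constant parity with $|I|\geq|T|/2$. Let $A_v$ be the event that some edge containing $v$ has its width outside $[1/B,B]$. By Lemma \ref{l:sparse}, the probability is at most $\E\prod_{v\in I}(\chi_{A_v}+4d^2B\delta)$. The events $A_v$, $v\in I$, involve disjoint sets of edges. Lemma \ref{l:widths} therefore bounds this expectation by $q^{2|I|}$.

\subsection{The bad set}

Let $R\geq2$ be an integer and let $A\geq B$. We tile $\Z^d$ by the blocks $Q_z=Rz+\{0,\dots,R-1\}^d$. Let $Q_z^*$ be the set of vertices within distance $3R$ of $Q_z$. The block $Q_z$ is \emph{bad} if $Q_z^*$ contains one of the following:
\begin{itemize}
\item a self-avoiding $*$-path with $R$ vertices, at least half of which are defective;
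\item an endpoint of an edge of $E(\Lambda)$ whose width is not in $[1/A,A]$.
\end{itemize}
The \emph{bad set} $\Bad$ is the union of the defective vertices and the bad blocks. It is finite. For $y\in\Bad$, let $\Cl(y)$ be the $*$-connected component of $y$ in $\Bad$. The following lemma is proved in Appendix \ref{a:peierls}.

\begin{lemma}\label{l:peierls}
For every $\eps\in(0,1)$ there are $q$ and $R_0$, depending only on $d$ and $\eps$, with the following property. If \eqref{e:defects} holds, $R\geq R_0$ and $2d\,\omega(A)\leq2^{-R}$, then for all $y\in\Z^d$ and $n\geq0$,
\begin{equation}\label{e:cluster}
\P\bigl(y\in\Bad,\ \diam\Cl(y)\geq n\bigr)\leq\eps(1+n)^{-2d-2}.
\end{equation}
\end{lemma}

We fix $\eps$ and choose the parameters in the following order: $q$, then $B$ and $\delta$, then $R\geq\max(R_0,14B/\delta)$, and finally $A$. None of them depends on $\Lambda$.

We also fix $x\in\Lambda$. Until Section \ref{s:conclusion}, we assume that
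\begin{equation}\label{e:far}
\dist(x,\Lambda^c)>4R .
\end{equation}
For a function $X$ on $\Z^d$ that vanishes outside $\Lambda$, we set
$$
\mathcal E(X)=\sum_{y\in\Lambda\setminus\Bad}\ \sum_{y'\sim y}(X_y-X_{y'})^2 .
$$

\subsection{Summing the local inequalities}

\begin{proposition}\label{p:sum}
There exists $C_1=C_1(d,A,R)$ such that, for all widths $a$ and all tangent fields $X$ on $K_a$,
$$
\E_a\,\mathcal E(X)\leq C_1\sum_{v\in\Lambda}\E_a|D'X_v|^2,\qquad D'=D_{\Lambda\setminus\{x\}} .
$$
\end{proposition}

\begin{proof}
Set $\kappa=1/2A$ and $S_y=\{u\in\Lambda\setminus\{x\}:|u-y|_\infty\leq2R\}$. Consider a configuration for which $y\in\Lambda\setminus\Bad$, and let $y'\sim y$, read as $o$ if $y'\notin\Lambda$. We show that $y$ and $y'$ are joined in the wired graph by $\kappa$-essential edges that are free in $S_y$.

\smallskip\noindent\emph{Step 1: short walks stay close to $y$.}
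We claim that
\begin{equation}\label{e:stay}
\parbox{0.8\textwidth}{a walk in $\Lambda$ that starts at $y$ or $y'$, and whose gaps add up to at most $7B$, stays within distance $R+1$ of $y$.}
\end{equation}
Otherwise, erasing loops gives a self-avoiding path with $R$ edges that starts at $y$ or $y'$ and has total gap at most $7B$. The block of $y$ is not bad, so more than half of the first $R$ vertices of this path are not defective. The edges leaving these vertices have gaps at least $\delta$. The total gap thus exceeds $R\delta/2\geq7B$, a contradiction.

Recall also that every edge with an endpoint within distance $3R$ of $y$ has its width in $[2\kappa,A]$.

\smallskip\noindent\emph{Step 2: a path of essential edges.}
Define modified widths $\tilde a_e=\max(a_e-\kappa,a_e/2)$, and let $\gamma$ be a shortest path from $y$ to $y'$ for $\tilde a$ in the wired graph. Since $y$ is not defective, the edge $\{y,y'\}$ has width at most $B$. Hence $|\gamma|\leq2B$. Each vertex of $\gamma$ other than $o$ is joined to $y$ or $y'$ by a part of $\gamma$ contained in $\Lambda$. Gaps are at most widths, so \eqref{e:stay} applies to these parts.

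Suppose that an edge $e$ of $\gamma$ is not $\kappa$-essential. Its endpoints are then joined by a self-avoiding path $\gamma'$ with at least two edges and with $|\gamma'|<a_e+\kappa\leq3B$. Each vertex of $\gamma'$ other than $o$ is reached from $y$ or $y'$ by a walk in $\Lambda$ of length at most $5B$. By \eqref{e:stay}, the edge $e$ and the edges of $\gamma'$ all have width at least $2\kappa$. On these edges $\tilde a=a-\kappa$. The modified length of $\gamma'$ is therefore less than $a_e+\kappa-2\kappa=\tilde a_e$, which contradicts the choice of $\gamma$.

\smallskip\noindent\emph{Step 3: these edges are free.}
Let $e$ be an edge of $\gamma$, and consider an escape from $S_y$. Its total gap is less than $2a_e+\kappa\leq5B$. Apply \eqref{e:stay} to a part of $\gamma$ followed by the escape. This shows that the escape ends either at $x$, with $|x-y|_\infty\leq R+2$, or at $o$, with $\dist(y,\Lambda^c)\leq R+2$. By \eqref{e:far}, these two cases cannot both occur. So $e$ is free in $S_y$.

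\smallskip\noindent\emph{Step 4: summation.}
Let $E_y$ be the set of $\kappa$-essential edges that meet $S_y$. By the previous steps,
$$
\chi_{\{y\notin\Bad\}}(X_y-X_{y'})^2\leq|E_y|\sum_{e\in E_y}(\nabla_eX)^2\chi_{\{e\text{ is free in }S_y\}} .
$$
The left-hand side vanishes identically on $K_a$ unless all edges meeting $S_y$ have width at most $A$. In that case, Proposition \ref{p:local} bounds its expectation by
$$
C(d,A,R)\sum_{|v-y|_\infty\leq2R+1}\E_a|D'X_v|^2,
$$
because $x\notin S_y$. The cubes in this sum have bounded overlap, so we can sum over $y$ and $y'$.
\end{proof}

\subsection{Gluing along the electric current}

\begin{lemma}\label{l:route}
There is an event $\mathcal G$ with $\P(\mathcal G)\geq1-7\eps$ on which every function $X$ vanishing outside $\Lambda$ satisfies
$$
X_x^2\leq C_d\,\eps^{-1}\,G_\Lambda(x,x)\,\mathcal E(X).
$$
\end{lemma}

\begin{proof}
Let $\theta_e=\nabla_eG_\Lambda(x,\cdot)$ be the unit current from $x$ to $\Lambda^c$, so that $\sum_e\theta_e^2=G_\Lambda(x,x)$. This flow has no cycles. Following it at random from $x$ produces a self-avoiding path $\Gamma$ that ends in $\Lambda^c$ and uses each edge $e$ with probability $|\theta_e|$; see \cite[Section 3.1]{LP}. We take $\Gamma$ independent of $(a,\varphi)$ and denote its law by $\mathbf P$. The function $m(y)=\mathbf P(y\in\Gamma)$ satisfies $\sum_ym(y)^2\leq4d\,G_\Lambda(x,x)$.

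For a $*$-component $\Cl$ of $\Bad$, let $\partial\Cl$ be the set of vertices that are $*$-adjacent to $\Cl$ and joined to infinity by a path avoiding $\Cl$. This set is disjoint from $\Bad$. It is connected for the nearest-neighbor relation, as is the exterior boundary of any finite $*$-connected set \cite[Lemma 2.23]{Ke}, \cite{Ti}.

Call $y$ \emph{enclosed} if, for some $\Cl$, every path from $y$ to infinity meets $\Cl$. In that case $\Cl$ contains a vertex $y+(n,0,\dots,0)$ with $0\leq n\leq\diam\Cl$. By \eqref{e:cluster}, a given vertex is enclosed with probability at most $2\eps$.

Assume that neither endpoint of $\Gamma$ is enclosed. Then the endpoints are joined by a path that avoids $\Bad$ and is contained in
$$
\hat\Gamma=\Gamma\cup\bigcup_{\Cl\cap\Gamma\neq\emptyset}\partial\Cl .
$$
Indeed, follow $\Gamma$ until the next vertex lies in some component $\Cl$. The current vertex belongs to $\partial\Cl$, since it is joined to $x$ outside $\Bad$. The vertex that follows the last visit of $\Gamma$ to $\Cl$ also belongs to $\partial\Cl$, since it is joined to the end of $\Gamma$ outside $\Cl$. We join these two vertices inside $\partial\Cl$ and continue. Since $X$ vanishes at the end of $\Gamma$, we obtain
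\begin{equation}\label{e:along}
|X_x|\leq\sum_{y\in(\hat\Gamma\cap\Lambda)\setminus\Bad}\ \sum_{y'\sim y}|X_y-X_{y'}| .
\end{equation}

Next, we have
$$
\mathbf P(y\in\hat\Gamma)\leq\hat m(y):=m(y)+\sum_zm(z)\,\chi_{\{z\in\Bad,\ \diam\Cl(z)\geq|y-z|_\infty-1\}} .
$$
By \eqref{e:cluster} and Minkowski's inequality,
$$
\|\hat m(y)\|_{L^2(\P)}\leq C_d\sum_zm(z)\,(1+|y-z|_\infty)^{-d-1}.
$$
The kernel is summable, so $\E\sum_y\hat m(y)^2\leq C_2\,G_\Lambda(x,x)$ for some $C_2=C_2(d)$.

Let $\mathcal G$ be the event that $x$ is not enclosed, that the end of $\Gamma$ is enclosed with $\mathbf P$-probability at most $1/2$, and that $\sum_y\hat m(y)^2\leq C_2\,\eps^{-1}G_\Lambda(x,x)$. These conditions fail with probabilities at most $2\eps$, $4\eps$ and $\eps$. On $\mathcal G$, we integrate \eqref{e:along} over the paths whose end is not enclosed, and we conclude by the Cauchy--Schwarz inequality.
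\end{proof}

\subsection{Conclusion of the proof}\label{s:conclusion}

Lemma \ref{l:route} applies only on an event of large probability. We therefore need a field for which $X_x$ is large with fixed probability, and not only in mean. This is the purpose of \eqref{e:bochner2}. The limit $\tau\to0$ plays the role of the variational formula for marginals in \cite{BBN}, and of the quantile Brascamp--Lieb inequality in \cite{MaP}.

By Markov's inequality, the widths satisfy $\P_a(\mathcal G)\geq4/5$ with probability at least $1-35\eps$. Fix such widths, and let $p$ be the density of $\varphi_x$ under $\P_a$. Let $X$ satisfy \eqref{e:stein} and \eqref{e:bochner2} for $h=\operatorname{sign}(\varphi_x)$. Testing \eqref{e:stein} against functions of $\varphi_x$ gives
$$
\E_a[X_x\mid\varphi_x=s]=\frac{\P_a(\varphi_x>|s|)}{p(s)} .
$$
This is at least $1/(4p(0))$ when $|s|$ is below the median of $|\varphi_x|$. Moreover, \eqref{e:PW} in the slices $\{\varphi_x=s\}$ and \eqref{e:bochner2} give
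$$
\E_a\bigl|X_x-\E_a[X_x\mid\varphi_x]\bigr|^2\leq\tau\diam(K_a)^2 .
$$
For $\tau$ small enough, the event $\{X_x\geq1/(8p(0))\}$ thus has $\P_a$-probability at least $2/5$. Its intersection with $\mathcal G$ has probability at least $1/5$. Lemma \ref{l:route}, Proposition \ref{p:sum} and \eqref{e:bochner2} now yield
$$
\frac1{320\,p(0)^2}\leq\E_a[X_x^2\chi_{\mathcal G}]\leq C_d\,\eps^{-1}G_\Lambda(x,x)\,\E_a\mathcal E(X)\leq C_d\,C_1\,\eps^{-1}G_\Lambda(x,x).
$$
By \eqref{e:p0}, $\E_a\varphi_x^2\leq C_3\,G_\Lambda(x,x)$ with $C_3=C_3(d,\eps,A,R)$. Averaging over the widths, we get
$$
\P\bigl(|\varphi_x|>t\sqrt{G_\Lambda(x,x)}\bigr)\leq35\eps+C_3t^{-2}.
$$

If \eqref{e:far} fails, then $|\varphi_x|$ is at most the sum of the widths along a fixed path with at most $4dR$ edges. By Lemma \ref{l:widths}, $\P(|\varphi_x|>4dRs)\leq4dR\,\omega(s)$ for $s\geq1$. Since $G_\Lambda(x,x)\geq1/2d$ and $\eps$ is arbitrary, \eqref{e:tight} follows in both cases.

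Finally, let $U$ be convex. By scaling, we may assume that $\sigma_U=1$. The potential has entered the choice of the parameters only through $\omega$. By Lemma \ref{l:widths}, \eqref{e:tight} therefore holds with $\eps=1/4$ and $t=t(d)$. The density of $\varphi_x$ is even and log-concave by Pr\'ekopa's theorem, so its value at $0$ is at least $3/(8t\sqrt{G_\Lambda(x,x)})$. Now \eqref{e:p0} gives \eqref{e:convex}. \qed

\subsection{Comparison between gluing methods}

The first method attaches a slice to every edge in every configuration, which is why it controls all observables. It needs the size of the slice to have large exponential moments, and we have proved this only for equal widths. The second method only needs degenerate slices to be rare, but it gives no information on $X$ inside the bad set. For this reason we do not obtain \eqref{e:domination} for general convex potentials. Both methods use the symmetry $\varphi\mapsto-\varphi$ and the geometry of $\Z^d$. Tilted boundary values, general graphs and scaling limits are not treated here.

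\section{Proof of Theorem \ref{t:lower}: lower bounds}\label{s:lower}

We shift the surface by a prescribed function, corrected so that tight edges are left unchanged. This idea is due to Richthammer \cite{Ri} and was adapted to surfaces in \cite{MiP}. We only need an infinitesimal version of it.

We use the random widths of Section \ref{s:monotone}. We choose $\delta$ such that \eqref{e:defects} holds for a small $q=q(d)$, to be fixed below. Let $h=G_\Lambda f$ and $H=\sca f{G_\Lambda f}=\sum_e(\nabla_eh)^2$. Note that $|f|^2\leq4dH$.

Let $T_v$ be the connected component of $v$ in the graph of $\delta$-tight edges, and let $T_e$ be the component of a tight edge $e$. A component with $k\geq2$ vertices contains at least $k/(2d+1)$ defective vertices. Hence
\begin{equation}\label{e:moment}
\E\bigl[|T_e|^6\chi_{\{e\text{ tight}\}}\bigr]\leq s(q):=\sum_{k\geq2}k^6N^kq^{k/(2d+1)},
\end{equation}
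and $s(q)\to0$ as $q\to0$.

For $\varphi\in\R^\Lambda$, give the edge $e\in E(\Lambda)$ the weight
$$
\min\bigl(1,\;(2\delta^{-1}(a_e-|\nabla_e\varphi|)-1)_+\bigr),
$$
and give weight $1$ to all other edges. Let $\rho$ be the resulting pseudo-distance on $\Z^d$. We define
$$
X_v=\min\bigl(1,\rho(v,\Lambda^c)\bigr)\,\frac{\sum_u(1-\rho(v,u))_+\,h_u}{\sum_u(1-\rho(v,u))_+} .
$$
This is a Lipschitz function of $\varphi$, and it vanishes for $v\notin\Lambda$. Moreover, $\nabla_eX=0$ whenever the gap of $e$ is at most $\delta/2$.

Only the vertices $u\in T_v$ contribute to the sums, and the denominator is at least $1$. The first factor equals $1$ unless $T_v$ meets $\Lambda^c$, where $h=0$. Writing $r_v$ for the oscillation of $h$ on $T_v$, we deduce that almost everywhere in $K_a$,
$$
|X_v-h_v|\leq2r_v,\qquad |DX_v|\leq C_d\,\delta^{-1}|T_v|^2r_v .
$$
Also $r_v^2\leq|T_v|\sum_e(\nabla_eh)^2$, where the sum runs over the tight edges of $T_v$. Summing over $v$ and using \eqref{e:moment}, we obtain
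$$
\E|X-h|^2\leq4s(q)H,\qquad\sum_v\E|DX_v|^2\leq C_d\,\delta^{-2}s(q)H .
$$
We fix $q$ such that $s(q)\leq1/64d$. Then $\E\sca fX\geq H-|f|\,\E|X-h|\geq H/2$.

The component of $X$ normal to a facet of $K_a$ vanishes in a neighborhood of that facet. This remains true after a sufficiently fine mollification. We can therefore integrate by parts without boundary terms:
$$
\E_a\sca fX=-\E_a\bigl[\sca f\varphi\Div X\bigr],\qquad
\E_a(\Div X)^2=\sum_{v,w}\E_a[\partial_wX_v\,\partial_vX_w]\leq\sum_v\E_a|DX_v|^2 .
$$
Averaging over $a$ and applying the Cauchy--Schwarz inequality gives
$$
H^2/4\leq C_d\,\delta^{-2}H\;\E\sca f\varphi^2 .
$$
This proves the theorem with $c=c_d\delta^2$. If $U$ is convex and $\sigma_U=1$, Lemma \ref{l:widths} allows us to take $\delta=\delta(d)$. The general convex case follows by scaling. \qed

\appendix
\section{Proof of Lemma \ref{l:peierls}}\label{a:peierls}

Assume that $q\leq(4\cdot3^d)^{-2}$, and put $p_R=(7R)^d2^{-R}$. Consider $j$ blocks whose indices are congruent modulo $9$. Their enlargements $Q_z^*$ are at mutual distance at least $2$.

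By \eqref{e:defects} and a union bound over the paths and their defective vertices, all these blocks are bad for the first reason with probability at most
$$
\bigl((7R)^d(2\cdot3^d\sqrt q)^R\bigr)^j\leq p_R^j .
$$
By Lemma \ref{l:widths}, the same bound holds for the second reason. If all $j$ blocks are bad, at least half of them are bad for the same reason. So they are all bad with probability at most $(2\sqrt{p_R})^j$. Any family of blocks has a proportion at least $9^{-d}$ in one congruence class. Hence, for $R$ large and some $c=c(d)>0$,
\begin{equation}\label{e:blocks}
\P(j\text{ given distinct blocks are all bad})\leq e^{-cRj}.
\end{equation}

On the event in \eqref{e:cluster}, there is a self-avoiding $*$-path in $\Bad$ that starts at $y$ and stops when it first reaches distance at least $n/2$ from $y$.

Suppose first that $n\leq10R$. Either this path consists of defective vertices, or there is a bad block within distance $5R$ of $y$. The probability is at most
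$$
q(3^dq)^{n/2}+C_d\,e^{-cR}.
$$

Suppose now that $n>10R$, so that the path has more than $R$ vertices. Each block it visits is bad or $*$-adjacent to a bad block. Indeed, take $R$ consecutive vertices of the path, one of which lies in that block. Either all of them are defective, or one of them lies in a bad block. We thus obtain a self-avoiding $*$-path of $j=\lceil n/2R\rceil$ blocks, starting at the block of $y$, each equal or $*$-adjacent to a bad block. At least $3^{-d}j$ of these bad blocks are distinct. By \eqref{e:blocks}, for $R$ large the probability is at most
$$
9^{dj}e^{-c3^{-d}Rj}\leq e^{-c'n},\qquad c'=c'(d)>0 .
$$

In both ranges of $n$, the bound is at most $\eps(1+n)^{-2d-2}$ once $q$ is small enough and $R$ is large enough, in terms of $d$ and $\eps$. \qed

\end{document}
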